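\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Sy}{\mathbb S}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\begin{document}
\begin{center}
\Large Dissipative solutions to the skew mean curvature flow and the\\ global vortex dynamics of the Gross--Pitaevskii equation
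\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine a law of motion for the vortices of the Gross--Pitaevskii equation which holds in the limit of vanishing core size $\eps$ for all times and in every dimension $n\geq3$. The only hypothesis on the data is an energy bound of order $|\log\eps|$. Every limit is a dissipative solution to the skew mean curvature (binormal) flow: it solves the weak form of the flow up to a positive semidefinite stress, whose trace is paid for in the energy inequality. The main step is a rigidity theorem for the stress on a moving rectifiable set. The result extends to energies of order up to $|\log\eps|^2$, where the vortices are described by a generalised Young measure.

Dissipative solutions enjoy weak-strong uniqueness. We deduce that every compactly supported integral cycle of codimension two generates a global weak skew mean curvature flow. We also prove the conjecture of Baldo, Jerrard, Orlandi and Soner on the $\Gamma$-limit of the Ginzburg--Landau energy with many vortices in dimension $n\geq4$.
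\end{abstract}

\section{Introduction}
This paper is about the motion of quantised vortices in a superfluid. The fluid occupies a set $\OO$, which is an open subset of $\R^n$ or a flat torus of dimension $n\geq3$. Its wave function $u:Q\to\mathbb C$, $Q=(0,\infty)\times\OO$, solves the Gross--Pitaevskii equation
\begin{align}\label{eq:GP}
ik\,\partial_tu+\tfrac12\Delta u=\eps^{-2}W'(|u|^2)u\quad\text{in }Q.
\end{align}
Here $\eps$ is the size of the vortex cores, $k>0$ fixes the unit of time, and the model potential is $W(\rho)=\frac14(1-\rho)^2$. If the energy is of order $|\log\eps|$, the vorticity concentrates as $\eps\to0$ on oriented rectifiable sets $\Gamma_t$ of codimension two \cite{JSo,ABO}. For $k\sim\frac12|\log\eps|$ it has long been conjectured that $\Gamma_t$ moves by skew mean curvature, see \cite{Jer}. This means that its velocity is the mean curvature vector turned by a right angle in the normal plane. For $n=3$ it is the binormal flow of curves.

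The conjecture was proved for round spheres in \cite{Jer}, and finer laws are known for leapfrogging rings and nearly parallel filaments \cite{JSm2,JSm3}. Recently del Pino, Juneman, Musso and Wei \cite{dPJMW} constructed solutions to \eqref{eq:GP} which follow any given smooth closed embedded binormal flow. When the number of vortices is much larger than $|\log\eps|$, Serfaty \cite{Ser} proved convergence to regular solutions of the Euler equations.

All these results require a regular limit and prepared data. However, filaments collide, and in higher dimensions smooth flows can blow up \cite{KY}. One therefore wants a law of motion for all times and all data. For the Ginzburg--Landau heat flow this is the theorem of Bethuel, Orlandi and Smets \cite{BOS}, by which the vortices form a Brakke flow. Its proof rests on a monotonicity formula and on a bound for $\partial_tu$, and neither is available for \eqref{eq:GP}. The best global result we know for \eqref{eq:GP} is due to Jerrard \cite{Jer}. He showed that the limit is a continuous family of integral cycles, and that for well-prepared data it is a weak solution to the flow \emph{provided it loses no volume}. Jerrard and Smets \cite{JSm1} later introduced varifold solutions to the binormal flow and proved global existence and weak-strong uniqueness. Their construction uses global smooth flows, so it is confined to curves, and it does not concern limits of \eqref{eq:GP}.

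Our purpose is to remove the proviso. We follow the strategy which Breit and Moyo \cite{BM} used for the stochastic Euler equations, and which goes back to \cite{DM,BDS} in the deterministic case. One records the concentrations of the quadratic term in a generalised Young measure. One then proves an energy inequality which contains the \emph{same} measure, and this leads to weak-strong uniqueness. We do not need the probabilistic part of \cite{BM}.

Our result can be described as follows. Let $\omega_t=\tau|\omega_t|$ be the limiting vorticity, $P_\tau$ the projection onto the normal plane of $\Gamma_t$, and $E_0$ the limit of the normalised initial energy. Then, for all times,
\begin{align}\label{eq:intro}
\begin{gathered}
\partial_t\omega+\curl\Div\big(P_\tau|\omega|+R\big)=0,\qquad R\geq0,\\
|\omega_t|(\OO)+\tfrac12\tr R_t(\OO)\leq E_0,
\end{gathered}
\end{align}
see Definition \ref{def:diss} and Theorem \ref{thm:main}. With $R=0$ this is the weak form of the skew mean curvature flow. If the number of vortices grows, at most like $|\log\eps|$, then $P_\tau$ is averaged by a Young measure and the stress of a mean flow is added.

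For the Euler equations a structure like \eqref{eq:intro} follows from convexity. Here it does not. Squeezing the cross-section of a vortex by a factor $1+\eta$ changes the stress by order $\eta$, but the energy only by order $\eta^2$, cf. \cite{KS}. So at a fixed time the error in the stress has no sign, and it is only bounded by the square root of the energy defect. We show that the dynamics excludes such configurations. After a parabolic blow-up, an anisotropic stress would force a moving Dirac mass to solve a forward-backward heat equation, which is impossible. To treat many vortices we find a small scale at which almost all of the vorticity lies in cubes containing boundedly many of them.

There are two further consequences. The existence theorem of \cite{JSm1} extends to all dimensions (Corollary \ref{cor:exist}). Moreover, we identify the limit energy of many vortices in dimension $n\geq4$, which was left open in \cite{BJOS} (Theorem \ref{thm:gamma}). We do not prove that $R$ vanishes after a singularity, or that the limit is unique from then on.

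Section \ref{sec:frame} contains the material on Young measures, Jacobians and equation \eqref{eq:GP}. In Section \ref{sec:diss} we define dissipative solutions and prove the convergence theorem and its consequences. Section \ref{sec:ws} shows that the concept is strong enough to determine the motion whenever a smooth flow exists.

\section{Mathematical framework}\label{sec:frame}
Throughout, $0<\eps<1/e$ and $\ell=|\log\eps|$. We write $\A$, $\Sy$ and $\Sy_+$ for the antisymmetric, symmetric and positive semidefinite $n\times n$ matrices. We set $A:B=\tr(AB^T)$. On $\A$ we use the scalar product $A\cdot B=\frac12A:B$ and its norm $|A|$. Further, $e\wedge f=e\otimes f-f\otimes e$ and
\[
(\nabla v)_{ab}=\partial_bv_a,\qquad(\curl v)_{ab}=\partial_av_b-\partial_bv_a,\qquad(\Div M)_a=\textstyle\sum_b\partial_bM_{ab}.
\]
For $X\in C_c^\infty(\OO;\A)$ the field $\Div X$ is divergence-free and $\int X\cdot\curl v=\int\Div X\cdot v$. An $\A$-valued distribution is \emph{closed} if $\partial_a\omega_{bc}+\partial_b\omega_{ca}+\partial_c\omega_{ab}=0$. Finally, $\square=(-1,1)^n$.

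\subsection{Generalised Young measures}
Let $\G\subset\A$ be the compact set of all $\tau=e\wedge f$ with $e,f$ orthonormal. The matrix $P_\tau=-\tau^2$ is the projection onto the plane spanned by $e$ and $f$. The \emph{mass norm} of $A\in\A$ is
\[
\|A\|_*=\min\Big\{\sigma(\G):\ \sigma\geq0,\ A=\int_\G\tau\dd\sigma\Big\}.
\]
For a measure $\omega$ we denote by $|\omega|$ and $\|\omega\|_*$ its variation with respect to the two norms.

\begin{definition}
A \emph{generalised Young measure} is a triple $\V=(\lambda,\nu,R)$, where
\begin{enumerate}[(a)]
\item $\lambda$ is a non-negative Radon measure on $Q$;
\item $(\nu_{t,x})$ is a $\lambda$-measurable family of probability measures on $\G$;
\item $R$ is an $\Sy_+$-valued Radon measure on $Q$.
\end{enumerate}
\end{definition}
The pair $(\lambda,\nu)$ corresponds to the concentration measure and the concentration angle of \cite{BM}, and to the oriented varifold of \cite{JSm1}. We shall recognise such triples by means of the convex cone
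\[
\CC=\Big\{\Big(\int_\G\tau\dd\sigma,\ \int_\G P_\tau\dd\sigma+S\Big):\ \sigma\geq0,\ S\in\Sy_+\Big\}\subset\A\times\Sy.
\]
It is closed, because the trace of the second entry equals $2\sigma(\G)+\tr S$.

\begin{lemma}\label{lem:rep}
Let $\omega$ be an $\A$-valued distribution and $\Sigma$ an $\Sy$-valued Radon measure on $Q$. Assume $(\omega(\phi),\Sigma(\phi))\in\CC$ whenever $0\leq\phi\in C_c^\infty(Q)$. Then $\omega=\langle\nu,\tau\rangle\lambda$ and $\Sigma=\langle\nu,P_\tau\rangle\lambda+R$ for some generalised Young measure.
\end{lemma}
\begin{proof}
The distributions $\frac12\tr\Sigma\pm\omega_{ab}$ are non-negative, so $\omega$ is a Radon measure. Take a locally finite smooth partition of unity $(\phi_i)$ with supports of diameter at most $h$, and a point $z_i$ in each support. Represent $(\omega(\phi_i),\Sigma(\phi_i))$ by $(\sigma_i,S_i)$. The measures $\sum_i\delta_{z_i}\otimes\sigma_i$ and $\sum_iS_i\delta_{z_i}$ are locally bounded as $h\to0$. Take weak* limits and disintegrate the first one.
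\end{proof}

An \emph{integral cycle} is a closed finite measure $\omega=\theta\tau\,\mathcal H^{n-2}|_\Gamma$. Here $\Gamma$ is countably $(n-2)$-rectifiable, $\theta$ takes positive integer values, and the kernel of $\tau(x)\in\G$ is the approximate tangent space of $\Gamma$. By the existence of tangent spaces \cite{Fed}, for $|\omega|$-a.e. $x$ we have
\begin{align}\label{eq:flat}
r^{2-n}|\omega|(B_r(x))\to c_n\theta(x),\qquad r^{1-n}\int_{B_r(x)}|P_{\tau(x)}(y-x)|\dd|\omega|(y)\to0
\end{align}
as $r\to0$, with $c_n>0$.

\subsection{Jacobians}
We assume that $W$ is smooth, that $W(\rho)=\frac14(1-\rho)^2$ for $\rho\leq2$, and that $W(\rho)\geq c\rho$ for $\rho\geq2$ with some $c>0$. We set
\begin{gather*}
e_\eps(u)=\tfrac12|\nabla u|^2+\eps^{-2}W(|u|^2),\qquad E_\eps(u)=\int_\OO e_\eps(u)\dd x,\\
ju=\operatorname{Im}(\bar u\nabla u),\qquad Ju=\operatorname{Im}(\nabla\bar u\otimes\nabla u)=\tfrac12\curl ju,\qquad Su=\operatorname{Re}(\nabla\bar u\otimes\nabla u).
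\end{gather*}
Since $(|u|-1)^2\leq CW(|u|^2)$, the truncation $\hat u=u/\max\{1,|u|\}$ satisfies
\begin{align}\label{eq:trunc}
e_\eps(\hat u)\leq e_\eps(u),\qquad j\hat u\otimes j\hat u\leq Su,\qquad|ju-j\hat u|\leq2(|u|-1)_+|\nabla u|\leq C\eps\,e_\eps(u).
\end{align}
We use two results from the literature. The first is from \cite{JSo,ABO}, see also \cite[Theorem 1]{BJOS}.

\begin{theorem}\label{thm:abo}
Let $B\subset\R^n$ be bounded, open and convex.
\begin{enumerate}[(a)]
\item If $\int_Be_\eps(u_\eps)\leq K\ell$ along a sequence $\eps\to0$, then a subsequence of $Ju_\eps/\pi$ converges in $\mathcal D'(B)$ to an integral cycle $\omega$, and $\pi|\omega|(B)\leq\liminf\ell^{-1}\int_Be_\eps(u_\eps)$.
\item For every integral cycle $\omega$ in $B$ there are $u_\eps\in H^1(B)$ with $Ju_\eps/\pi\to\omega$ in $\mathcal D'(B)$ and $\ell^{-1}\int_Be_\eps(u_\eps)\to\pi|\omega|(B)$.
\end{enumerate}
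\end{theorem}

The second is the planar estimate \cite[Theorem 2.1]{JSo}. The integer part in it will be important.

\begin{theorem}\label{thm:js}
There is $\gamma\in(0,\frac12]$ with the following property. Let $D\subset\R^2$ be a square, let $u\in H^1(D)$ with $|u|\leq1$, and put $m=\ell^{-1}\int_De_\eps(u)$. Then every Lipschitz function $\phi$ with compact support in $D$ satisfies
\[
\Big|\int_D\phi\,(Ju)_{12}\dd x\Big|\leq\pi\Big\lfloor\frac{2m}\pi\Big\rfloor\|\phi\|_\infty+C_D\,\eps^\gamma(1+m)\|\phi\|_{C^{0,1}}.
\]
\end{theorem}
Slicing and \eqref{eq:trunc} give, for a cube $B\subset\R^n$ and $X\in C_c^1(B;\A)$,
\begin{align}\label{eq:jac}
\Big|\int_BX\cdot Ju\dd x\Big|\leq C_B\|X\|_{C^1}\Big(1+\frac1\ell\int_Be_\eps(u)\dd x\Big).
\end{align}
The next lemma is a version of the product estimate of \cite{SS}.

\begin{lemma}\label{lem:aniso}
In the setting of Theorem \ref{thm:abo}(a) assume $Ju_\eps/\pi\to\omega=\tau|\omega|$. For every positive definite $A\in\Sy$ and $0\leq\phi\in C_c(B)$,
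\[
\liminf_{\eps\to0}\int\phi\,A:\frac{Su_\eps}{\pi\ell}\dd x\geq2\int\phi\,|A^{1/2}\tau A^{1/2}|\dd|\omega|.
\]
\end{lemma}
\begin{proof}
Let $L=A^{1/2}$ and $\tilde u(y)=u_\eps(Ly)$. Then $|\nabla\tilde u|^2=A:Su_\eps$ and $J\tilde u=L(Ju_\eps)L$ at corresponding points. For a ball $B'\subset B$ apply Theorem \ref{thm:abo}(a) to $\tilde u$ on $L^{-1}B'$, with $c\eps$ in place of $\eps$. Letting $c\to\infty$ removes the potential, and we obtain the claim with $\mathbf 1_{B'}$ in place of $\phi$. By differentiation of measures, every weak* limit of $A:Su_\eps/(\pi\ell)$ dominates $2|L\tau L|\,|\omega|$.
\end{proof}

We also need an isoperimetric inequality, which says that small energy produces much smaller vorticity.

\begin{lemma}\label{lem:iso}
Let $\psi\in C_c^\infty(\square)$, $u\in H^1(\square)$ and $m=\ell^{-1}\int_\square e_\eps(u)$. Then
\[
\Big|\int_\square\psi\,Ju\dd x\Big|\leq C_\psi\Big(m^{\frac{n-1}{n-2}}+\eps^\gamma(1+m)\Big).
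\]
\end{lemma}
\begin{proof}
By \eqref{eq:trunc} we may assume $|u|\leq1$. It suffices to treat the entry $J_{12}$ of $J=Ju$. Write $x=(x_1,x_2,x')$, and let $Z$ be the set of those $x'$ whose slice has energy at least $\ell$. Then $|Z|\leq m=:h^{n-2}$. By Theorem \ref{thm:js} the slices with $x'\notin Z$ contribute at most $C\eps^\gamma$.

Every Borel set $Z\subset\R^d$ with $|Z|\leq h^d$ splits into $d$ Borel sets, one for each coordinate direction, such that each set meets every line of its direction in length at most $h$. This is clear for $d=1$. For $d>1$ let $Y\subset\R^{d-1}$ parametrise the lines in the last direction which meet $Z$ in length greater than $h$. Then $|Y|\leq h^{d-1}$. Assign $Z\setminus(Y\times\R)$ to the last direction, and split the rest by applying the induction hypothesis to $Y$.

Let $Z_3,\dots,Z_n$ be this partition of our set $Z$, and let $\zeta_c(x')$ be the primitive of $\mathbf 1_{Z_c}$ in $x_c$ which vanishes at $x_c=-1$. Then $0\leq\zeta_c\leq\min\{h,2\}$. We test $\partial_cJ_{12}+\partial_1J_{2c}+\partial_2J_{c1}=0$ with $\psi\zeta_c$. This is allowed, since $J\in L^1$ and $\psi\zeta_c$ is Lipschitz in $(x_1,x_2,x_c)$. We get
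\[
\int\psi\mathbf 1_{Z_c}J_{12}\dd x=-\int\zeta_c\big(\partial_c\psi\,J_{12}+\partial_1\psi\,J_{2c}+\partial_2\psi\,J_{c1}\big)\dd x.
\]
To each term on the right apply Theorem \ref{thm:js} in the planes of its two indices. In these planes the test function has supremum at most $Ch$ and Lipschitz norm at most $C$. So the right-hand side is bounded by $Chm+C\eps^\gamma(1+m)$.
\end{proof}

\subsection{The Gross--Pitaevskii equation}
\begin{definition}[Finite energy solution]\label{def:GP}
A solution $u$ to \eqref{eq:GP} is a \emph{finite energy solution} if
\begin{enumerate}[(a)]
\item $u\in C([0,\infty);H^1_{\rm loc}(\OO))$ and $E_\eps(u(t))\leq E_\eps(u(0))<\infty$ for all $t$;
\item $k\,\partial_t|u|^2+\Div ju=0$ in $\mathcal D'(Q)$;
\item $k\frac{\mathrm d}{\mathrm dt}\int ju\cdot\varphi\dd x=\int Su:\nabla\varphi\dd x$ for all divergence-free $\varphi\in C_c^\infty(\OO;\R^n)$.
\end{enumerate}
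\end{definition}
Only these three properties will be used. The choice $\varphi=\Div X$ in (c) gives
\begin{align}\label{eq:Jeq}
2k\,\partial_tJu+\curl\Div Su=0.
\end{align}
Properties (b) and (c) follow from (a) by mollification whenever the right-hand side of \eqref{eq:GP} is locally square integrable. For the model potential and $\OO=\R^3$, such solutions exist for all data of finite energy \cite{Ger}. If $W$ is affine for large $\rho$, the nonlinearity is globally Lipschitz. Then \cite[Theorem 3.3.1]{Caz} gives global solutions with conserved energy for all $H^1$ data in any dimension, on the torus or on a cube with Neumann conditions.

\section{Dissipative solutions}\label{sec:diss}
Let $N=N_\eps$ be a number with $1\leq N\leq C\ell$, which measures how many vortices there are. We choose
\begin{align}\label{eq:scal}
k=2\pi N+\frac\ell2,\qquad g=2\pi Nk,\qquad\alpha_\eps=\frac{2\pi N}k\to\alpha,\qquad\beta_\eps=\frac\ell{2k}\to\beta=1-\alpha,
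\end{align}
where the limits exist along a subsequence and $\beta>0$. For maps $u_\eps$ we put
\begin{align}\label{eq:quant}
\omega_\eps=\frac{Ju_\eps}{\pi N},\qquad M_\eps=\frac{Su_\eps}g,\qquad w_\eps=\frac{j\hat u_\eps}{\sqrt g}.
\end{align}
The case of boundedly many vortices is $N=1$, for which $\alpha=0$ and $\beta=1$.

\begin{definition}[Dissipative solution]\label{def:diss}
A triple $(\omega,v,\V)$ is a \emph{dissipative solution} with initial energy $E_0$ if
\begin{enumerate}[(a)]
\item $(\omega_t)_{t\geq0}$ is a weakly* continuous family of closed, finite, $\A$-valued measures on $\OO$;
\item for $\alpha>0$ we have $v\in L^\infty(0,\infty;L^2(\OO))$, $\Div v=0$ and $\curl v=\omega$, while $v=0$ for $\alpha=0$;
\item $\V=(\lambda,\nu,R)$ is a generalised Young measure with $\lambda=\lambda_t\dd t$, $R=R_t\dd t$ and $\omega_t=\langle\nu_{t,x},\tau\rangle\lambda_t$ for a.e. $t$;
\item for all $X\in C_c^\infty(\OO;\A)$ and $t\geq0$,
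\begin{gather}
\int X\cdot\dd\omega_t=\int X\cdot\dd\omega_0+\int_0^t\!\!\int\nabla\Div X:\dd M_s\dd s,\label{eq:weak}\\
M_t=\alpha\,v\otimes v\dd x+\beta\langle\nu_{t,x},P_\tau\rangle\lambda_t+R_t;\label{eq:M}
\end{gather}
\item for a.e. $t$ the energy inequality holds:
\begin{align}\label{eq:en}
\frac\alpha2\int_\OO|v|^2\dd x+\beta\lambda_t(\OO)+\frac12\tr R_t(\OO)\leq E_0.
\end{align}
\end{enumerate}
The solution is \emph{integral} if $\alpha=0$, every $\omega_t=\tau|\omega_t|$ is an integral cycle, $\lambda_t=|\omega_t|$ and $\nu_{t,x}=\delta_{\tau(t,x)}$.
\end{definition}

\begin{remark}
An integral solution is precisely a solution to \eqref{eq:intro}. For a.e. $t$ it satisfies
\[
\Big|\frac{\mathrm d}{\mathrm dt}\int X\cdot\dd\omega_t-\int\nabla\Div X:P_\tau\dd|\omega_t|\Big|\leq2\|\nabla\Div X\|_\infty\big(E_0-|\omega_t|(\OO)\big).
\]
When the right-hand side vanishes this is the weak flow of \cite{Jer}. The term $R$ cannot be left out of \eqref{eq:M}. Indeed, the plane waves $\exp(i\zeta\cdot x-i|\zeta|^2t/2k)$ on the torus, with $N=1$ and $|\zeta|^2\sim\ell$, produce a stress of rank one. For $n=3$, $\alpha>0$, $R=0$ and $\nu$ a Dirac mass, \eqref{eq:weak} is the vorticity form of
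\begin{align}\label{eq:HVBK}
\partial_tv+\alpha\Div(v\otimes v)+\nabla p=\beta\Div\frac{\vec\omega\otimes\vec\omega}{|\vec\omega|},\qquad\vec\omega=\nabla\times v,
\end{align}
the Hall--Vinen--Bekarevich--Khalatnikov model at zero temperature.
\end{remark}

Here is the main result of the paper.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:scal}. Let $u_\eps$, $\eps\to0$, be a sequence of finite energy solutions to \eqref{eq:GP} with $E_\eps(u_\eps(0))/g\to E_0<\infty$. Then there is a dissipative solution with initial energy $E_0$ such that, along a subsequence,
\[
\omega_\eps(t)\to\omega_t\ \text{ in }\mathcal D'(\OO)\text{ for every }t\geq0,\qquad M_\eps\rightharpoonup^*M_t\dd t\ \text{ in }Q.
\]
If $\alpha>0$, then $ju_\eps/(2\pi N)\to v$ in $\mathcal D'(Q)$. If $N=1$, the solution is integral.
\end{theorem}

\begin{corollary}\label{cor:exist}
Let $\alpha=0$ and let $\omega_0$ be an integral cycle with compact support in $\R^n$. Then there is a dissipative solution on $\R^n$ starting from $\omega_0$ such that $E_0=|\omega_0|(\R^n)$, $R=0$, and $\omega_t$ is an integral cycle for every $t\geq0$.
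\end{corollary}
For $n=3$ these solutions are the weak binormal curvature flows of \cite{JSm1}.

The proof of Theorem \ref{thm:main} also identifies the limit energy for $N\to\infty$. This was done for $n=3$ in \cite[Theorem 2]{BJOS}. For $n\geq4$ that paper proves a lower bound with the smaller comass norm, and conjectures in a remark that the mass norm is the correct one.

\begin{theorem}\label{thm:gamma}
Let $\OO\subset\R^n$ be a bounded Lipschitz domain. Assume \eqref{eq:scal} and $N\to\infty$, and put $\mathcal E(\omega,w)=\frac12\int_\OO|w|^2\dd x+\beta\|\omega\|_*(\OO)$.
\begin{enumerate}[(a)]
\item If $u_\eps\in H^1(\OO)$ and $(\omega_\eps,w_\eps)\to(\omega,w)$ in $\mathcal D'(\OO)$, then $\liminf E_\eps(u_\eps)/g\geq\mathcal E(\omega,w)$.
\item Let $\omega$ be a finite measure which is the curl of a finite vector measure, and let $w\in L^2(\OO)$ satisfy $\curl w=\sqrt\alpha\,\omega$. Then there are $u_\eps$ with $(\omega_\eps,w_\eps)\to(\omega,w)$ in $\mathcal D'(\OO)$ and $E_\eps(u_\eps)/g\to\mathcal E(\omega,w)$.
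\end{enumerate}
\end{theorem}

We prove Theorem \ref{thm:main} in the next four subsections, and then turn to the other two statements.

\subsection{A priori estimates and compactness}
For all $t$ we have $E_\eps(u_\eps(t))\leq(E_0+o(1))g\leq CN\ell$. Hence
\begin{align}\label{eq:ap}
\tfrac12\int_\OO\tr M_\eps(t)\dd x\leq E_0+o(1),\qquad0\leq w_\eps\otimes w_\eps\leq M_\eps.
\end{align}
Along a subsequence $M_\eps\rightharpoonup^*M=M_t\dd t$ with $\frac12\tr M_t(\OO)\leq E_0$, and $w_\eps\rightharpoonup^*w$ in $L^\infty(0,\infty;L^2(\OO))$. By \eqref{eq:jac}, $\omega_\eps(t)$ is bounded as a distribution of order one, uniformly in $t$ and $\eps$. By \eqref{eq:Jeq},
\[
\partial_t\omega_\eps+\curl\Div M_\eps=0.
\]
So $t\mapsto\int X\cdot\omega_\eps(t)$ is Lipschitz with constant $C\|X\|_{C^2}$. By the Arzel\`a--Ascoli theorem and a diagonal argument, $\omega_\eps(t)\to\omega_t$ in $\mathcal D'(\OO)$ for every $t$. The limit is closed and satisfies \eqref{eq:weak}.

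If $\alpha>0$ we put $v=w/\sqrt\alpha$. By \eqref{eq:trunc} we have $ju_\eps/(2\pi N)\to v$, and thus $\curl v=\omega$. Since $|u_\eps|\to1$ in $L^\infty(0,\infty;L^2)$, Definition \ref{def:GP}(b) gives $\Div v=0$.

It remains to prove that $M$ has the form \eqref{eq:M}. Once this is done, \eqref{eq:en} is the bound on $\tr M_t$. It yields $|\omega_t|(\OO)\leq E_0/\beta$ for a.e. $t$, hence for every $t$ by continuity in $\mathcal D'$, and this gives (a).

\subsection{Rigidity of the stress}
The following proposition does not involve \eqref{eq:GP}. Blowing up a measure subject to a linear differential constraint is a known technique, see \cite{AS,DR}. Here we use the parabolic scaling, and we use the time derivative to gain compactness of the time slices.

\begin{proposition}\label{prop:rigid}
Let $I$ be a bounded open interval and $B$ an open cube. Let $\omega=\omega_t\dd t$ be a finite measure on $I\times B$ such that $\omega_t$ is an integral cycle for a.e. $t$. Let $M$ be a finite $\Sy$-valued measure with
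\begin{align}\label{eq:lin}
\partial_t\omega+\curl\Div M=0.
\end{align}
Put $\mu_t=|\omega_t|$ and $\mu=\mu_t\dd t$, and write $\omega=\tau\mu$ and $M=M^a\mu+M^s$ with $M^s\perp\mu$. Then there is a scalar function $c$ such that $M^aP_\tau=cP_\tau$ holds $\mu$-a.e.
\end{proposition}
\begin{proof}
\emph{Step 1: choice of the point.} Apply Egorov's theorem to \eqref{eq:flat} along dyadic radii. It shows that $\mu$-almost all of $I\times B$ is covered by countably many Borel sets $G$ with the following property. For all $(t,x)\in G$ and $r\leq r_G$,
\begin{align}\label{eq:egorov}
\mu_t(B_r(x))\geq c_n'r^{n-2},\qquad\int_{B_r(x)}|P_{\tau(t,x)}(y-x)|\dd\mu_t(y)\leq\eta_G(r)r^{n-1},
\end{align}
where $c_n'>0$ and $\eta_G(r)\to0$ as $r\to0$. Fix one such $G$.

Let $K_r=z_0+[-r^2,r^2]\times[-r,r]^n$. These boxes are centred, parallel to the axes, and ordered by inclusion up to translation. Besicovitch's covering theorem holds for such families \cite{dG}, and with it the differentiation theorem for Radon measures. So for $\mu$-a.e. $z_0\in G$ we have $\liminf_{r\to0}r^{-n-2}\mu(K_r)>0$ and
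\begin{align}\label{eq:leb}
\mu(K_r\setminus G)+|M^s|(K_r)+\int_{K_r}\big(|\tau-\tau_0|+|M^a-M_0|\big)\dd\mu=o(\mu(K_r)),
\end{align}
where $\tau_0=\tau(z_0)$ and $M_0=M^a(z_0)$. Fix such a point and take it as the origin. Let $\kappa=1/(4\sqrt n)$. There are radii $r_j\to0$ with $\mu(K_{\kappa r_j})\geq\kappa^{n+3}\mu(K_{r_j})$, since otherwise the lower limit above would vanish.

\emph{Step 2: blow-up.} Let $\mu^j$, $\omega^j$ and $M^j$ be the images of $\mu$, $\omega$ and $M$ under $(t,x)\mapsto(t/r_j^2,x/r_j)$, divided by $\mu(K_{r_j})$. They satisfy \eqref{eq:lin}. Let $G^j$ be the image of $G$. Choose orthonormal coordinates $x=(y,x')\in\R^2\times\R^{n-2}$ in which $\tau_0=e_1\wedge e_2$ and $M_0=(m_{ab})$. Put
\[
D=\{|y|<\tfrac12\},\qquad D'=\{|x'|<\tfrac12\},\qquad Z=D\times D'.
\]
The set $(-1,1)\times Z$ lies in the rescaled $K_{r_j}$ and compactly contains the rescaled $K_{\kappa r_j}$. On this set a subsequence of $\mu^j$ therefore converges weakly* to a finite measure $\sigma\neq0$. By \eqref{eq:leb}, $\omega^j\rightharpoonup^*\tau_0\sigma$ and $M^j\rightharpoonup^*M_0\sigma$.

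Since $\tau_0\sigma$ is closed, we have $\nabla_{x'}\sigma=0$. Thus $\sigma=\varsigma\otimes\mathrm dx'$ for a measure $\varsigma$ on $(-1,1)\times D$. The entries $(1,2)$ and $(a,b)$, $a\leq2<b$, of \eqref{eq:lin} become
\begin{gather}
\partial_t\varsigma+\mathcal L\varsigma=0,\qquad\mathcal L=m_{12}(\partial_1^2-\partial_2^2)+(m_{22}-m_{11})\partial_1\partial_2,\label{eq:heat}\\
\partial_a(m_{b1}\partial_1+m_{b2}\partial_2)\varsigma=0.\label{eq:mixed}
\end{gather}

\emph{Step 3: the time slices are Dirac masses.} Let $\phi\in C_c^\infty(Z)$. By \eqref{eq:lin} the functions $t\mapsto\int\phi\,\tau_0\cdot\dd\omega^j_t$ are bounded in $BV(-1,1)$, hence precompact in $L^1$. By \eqref{eq:leb} they differ from $t\mapsto\int\phi\dd\mu^j_t$ by a null sequence in $L^1$. We pass to a diagonal subsequence for a countable dense set of functions $\phi$, including cut-off functions which exhaust $Z$. Then $\varsigma=\varsigma_t\dd t$, and for a.e. $t$
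\[
\mu^j_t\rightharpoonup^*\sigma_t=\varsigma_t\otimes\mathrm dx'\ \text{ in }Z,\qquad\mu^j_t(Z\setminus G^j_t)\to0,
\]
where $G^j_t$ is the slice of $G^j$.

Fix such a $t$ with $\sigma_t\neq0$. Take $\bar x=(\bar y,\bar x')$ in the support of $\sigma_t$, and $\delta>0$ with $\overline{B_{2\delta}(\bar x)}\subset Z$. There are points $x_j\in G^j_t$ with $x_j\to\bar x$. Let $P_j$ be the projection $P_\tau$ at the corresponding point of $G$. Since $Z\subset B_2(x_j)$, the two bounds in \eqref{eq:egorov} give
\[
\int_Z|P_j(x-x_j)|\dd\mu^j_t\leq C\delta^{2-n}\eta_G(2r_j)\,\mu^j_t(B_\delta(x_j))\to0.
\]
Along a subsequence $P_j$ converges to a projection of rank two. So $\sigma_t$ is supported in an affine plane of dimension $n-2$. Its support contains $\{\bar y\}\times D'$, so this plane is $\{y=\bar y\}$. We conclude that
\[
\varsigma_t=\varrho(t)\delta_{y(t)}\quad\text{for a.e. }t,
\]
where $\varrho\geq0$ is integrable and positive on a set of positive measure.

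\emph{Step 4: conclusion.} Equation \eqref{eq:mixed} holds for a.e. slice. It can hold for a Dirac mass only if $m_{b1}=m_{b2}=0$ for all $b>2$.

For $\phi\in C_c^\infty(D)$ let $f_\phi(t)=\int\phi\dd\varsigma_t$. By \eqref{eq:heat} this function has an absolutely continuous representative with $f_\phi'=-\varrho\,\mathcal L\phi(y(t))$. Let $\chi\in C_c^\infty(D)$ and let $l$ be a linear function. Since $\varsigma_t$ is a Dirac mass, $f_\chi f_{\chi l^2}-f_{\chi l}^2=0$. We differentiate this identity and obtain, for a.e. $t$,
\[
0=\varrho^2\big[\chi l^2\mathcal L\chi+\chi\mathcal L(\chi l^2)-2\chi l\,\mathcal L(\chi l)\big](y(t))=\varrho^2\chi(y(t))^2\,\mathcal L(l^2).
\]
Hence the constant $\mathcal L(l^2)$ vanishes for every $l$. The choices $l=y_1$ and $l=y_1+y_2$ give $m_{12}=0$ and $m_{11}=m_{22}$. Altogether $M_0P_{\tau_0}=m_{11}P_{\tau_0}$.
\end{proof}

\subsection{Boundedly many vortices}
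We now combine the rigidity with the lower bound for the energy. We only assume a bound which is integrated in time, because no more will be available in the next subsection.

\begin{proposition}\label{prop:local}
Let $I$ and $B$ be as above. Along a sequence $\eps\to0$, let $u_\eps\in C(\bar I;H^1(B))$ satisfy $\int_{I\times B}e_\eps(u_\eps)\leq K\ell$ and
\begin{align}\label{eq:b}
\partial_tJu_\eps+\frac{b_\eps}\ell\curl\Div Su_\eps=0,
\end{align}
with numbers $b_\eps\to b>0$. Then, along a subsequence, $Ju_\eps/\pi\to\omega_t\dd t$ in $\mathcal D'(I\times B)$ and $Su_\eps/(\pi\ell)\rightharpoonup^*M$. For a.e. $t$ the measure $\omega_t=\tau|\omega_t|$ is an integral cycle, and
\[
M\geq P_\tau|\omega_t|\dd t.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:jac} and \eqref{eq:b} the functions $t\mapsto\int X\cdot Ju_\eps(t)$ are bounded in $W^{1,1}(I)$ by $C\|X\|_{C^2}$. Helly's theorem gives a subsequence with $Ju_\eps(t)/\pi\to\omega_t$ for every $t$, and convergence in $\mathcal D'(I\times B)$ follows. We may assume that $M$ exists. By Fatou's lemma and Theorem \ref{thm:abo}(a), $\omega_t$ is an integral cycle for a.e. $t$, and $\mu=|\omega_t|\dd t$ is finite.

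Let $A$ be positive definite, $0\leq\phi\in C_c(I\times B)$ and $\eta>0$. Apply Fatou's lemma to
\[
t\mapsto\int_B\Big(\phi\,A:\frac{Su_\eps}{\pi\ell}+\eta\,\frac{e_\eps(u_\eps)}\ell\Big)\dd x.
\]
For a.e. $t$, a subsequence realising the lower limit has bounded normalised energy, so Lemma \ref{lem:aniso} applies to it. After $\eta\to0$ we get $A:M\geq2|A^{1/2}\tau A^{1/2}|\mu$.

Write $M=M^a\mu+M^s$. By a density argument, $\mu$-a.e. we have $A:M^a\geq2|A^{1/2}\tau A^{1/2}|$ for all $A\in\Sy_+$ simultaneously. The choice $A=P_\tau$ gives $P_\tau:M^a\geq2$. Proposition \ref{prop:rigid}, applied to $\omega$ and $bM$, gives $M^aP_\tau=cP_\tau$. Hence $c\geq1$. The matrix $M^a$ is positive semidefinite and commutes with $P_\tau$, so $M^a\geq P_\tau$. Finally, $M^s\geq0$.
\end{proof}

\emph{Proof of Theorem \ref{thm:main} for $N=1$.} Every $\omega_t$ is an integral cycle by Theorem \ref{thm:abo}(a). By \eqref{eq:Jeq} we have \eqref{eq:b} with $b_\eps=\beta_\eps\to1$, and $M_\eps=\beta_\eps Su_\eps/(\pi\ell)$. Proposition \ref{prop:local} shows that $R=M-P_\tau|\omega_t|\dd t\geq0$. \qed

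\subsection{Unboundedly many vortices}\label{sec:many}
Fix an even, non-negative function $\psi(t,x)=\psi_0(t)\psi_1(x)$, where $\psi_0\in C_c^\infty(-1,1)$ and $\psi_1\in C_c^\infty(\square)$ have integral one. Let $\mathcal U_\eps$ be the set of all $u\in C([-1,1];H^1(\square))$ which satisfy \eqref{eq:b} with some coefficient in $[\beta/2,1]$. For such $u$ put
\[
\mathsf m(u)=\frac1\ell\int e_\eps(u),\qquad\mathsf J(u)=\frac1\pi\int\psi Ju,\qquad\mathsf S(u)=\frac1{\pi\ell}\int\psi Su,
\]
with integrals over $(-1,1)\times\square$.

\begin{lemma}\label{lem:cell}
\begin{enumerate}[(a)]
\item If $u\in\mathcal U_\eps$ and $\mathsf m=\mathsf m(u)\leq1$, then $|\mathsf J(u)|\leq C\big(\mathsf m^{\frac n{n-1}}+\eps^\gamma\big)$.
\item For each $K$ we have $\sup\{\dist((\mathsf J(u),\mathsf S(u)),\CC):u\in\mathcal U_\eps,\ \mathsf m(u)\leq K\}\to0$ as $\eps\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
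Part (b) follows from Proposition \ref{prop:local} by contradiction. For (a) put $f(t)=\int\psi_1Ju(t)\dd x$ and $m(t)=\ell^{-1}\int_\square e_\eps(u(t))\dd x$. At some time we have $m(t)\leq\mathsf m$, and there $|f|\leq C(\mathsf m+\eps^\gamma)$ by Lemma \ref{lem:iso}. Since $\int|f'|\dd t\leq C\mathsf m$ by \eqref{eq:b}, this bound holds at all times. Using Lemma \ref{lem:iso} once more,
\[
|f(t)|\leq C\min\big\{\mathsf m,m(t)^{\frac{n-1}{n-2}}\big\}+C\eps^\gamma(1+m(t))\leq C\mathsf m^{\frac1{n-1}}m(t)+C\eps^\gamma(1+m(t)).
\]
Integration in $t$ gives (a).
\end{proof}

\emph{Proof of Theorem \ref{thm:main} for general $N$.} We claim that
\begin{align}\label{eq:claim}
\Big(\omega(\phi),\ \frac1\beta(M-w\otimes w)(\phi)\Big)\in\CC\qquad\text{for all }0\leq\phi\in C_c^\infty(Q).
\end{align}
By Lemma \ref{lem:rep} this implies \eqref{eq:M}; for $\alpha=0$ we include $w\otimes w$ in $R$. Since $\lambda$ and $R$ are dominated by multiples of $\tr M_t\dd t$, they disintegrate in time. So \eqref{eq:claim} completes the proof.

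Using a partition of unity, we may assume that the support $\mathcal K$ of $\phi$ lies in $(0,T)\times B$ for a small cube $B\Subset\OO$. Fix $\vartheta\in(0,\gamma/4)$. The constants $C$ below do not depend on $\eps$, $\vartheta$, or the parameters $\delta$ and $K$ of Step 3.

\emph{Step 1: choice of a scale.} Let $\psi_{1,r}=r^{-n}\psi_1(\cdot/r)$. By Plancherel's theorem,
\[
\int_0^\infty r^2\|\nabla\psi_{1,r}*f\|_{L^2}^2\,\frac{\mathrm dr}r\leq C\|f\|_{L^2}^2.
\]
We apply this to $f=\mathbf 1_Bj\hat u_\eps(t)$, for which $\|f\|_{L^2}^2\leq CN\ell$. The interval $[\eps^\vartheta,\eps^{\vartheta/2}]$ has logarithmic length $\vartheta\ell/2$. So it contains a number $r=r_\eps$ with
\[
\int_0^T\|\nabla\psi_{1,r}*(\mathbf 1_Bj\hat u_\eps)\|_{L^2}^2\dd t\leq\frac{CN}{\vartheta r^2}.
\]
With $\tilde\eps=\eps/r$ we have $Nr^2\to0$ and $\tilde\eps^\gamma/r^2\to0$.

In this proof a bar denotes convolution with $r^{-n-2}\psi(t/r^2,x/r)$. Since $r\to0$, we still have $\bar\omega_\eps\to\omega$, $\bar M_\eps\to M$ and $\bar w_\eps\to w$ in the sense of distributions. Split $ju_\eps=j\hat u_\eps+(ju_\eps-j\hat u_\eps)$ and use \eqref{eq:trunc}. On $\mathcal K$ this gives $\bar\omega_\eps=\omega_\eps'+\omega_\eps''$ with
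\begin{align}\label{eq:L2}
\|\omega_\eps'\|_{L^2(\mathcal K)}^2\leq\frac C{\vartheta Nr^2},\qquad\|\omega_\eps''\|_{L^1(\mathcal K)}\leq\frac{C\eps\ell}r\to0.
\end{align}

\emph{Step 2: rescaling.} For $z=(t,x)\in\mathcal K$ put $u^z(s,y)=u_\eps(t+r^2s,x+ry)$. By \eqref{eq:Jeq} this map satisfies \eqref{eq:b} with parameter $\tilde\eps$ and coefficient
\[
b_\eps=\frac{|\log\tilde\eps|}{2k}\in[(1-\vartheta)\beta_\eps,\beta_\eps].
\]
So $u^z\in\mathcal U_{\tilde\eps}$ for small $\eps$. Along a subsequence $b_\eps\to b\in[(1-\vartheta)\beta,\beta]$. We compute $\mathsf m$, $\mathsf J$ and $\mathsf S$ with the parameter $\tilde\eps$. A change of variables and Fubini's theorem give
\begin{align}\label{eq:resc}
\Big(\bar\omega_\eps(z),\frac{\bar M_\eps(z)}{b_\eps}\Big)=\frac{(\mathsf J(u^z),\mathsf S(u^z))}{Nr^2},\qquad\int_{\mathcal K}\mathsf m(u^z)\dd z\leq\frac{Cr^2N\ell}{|\log\tilde\eps|}\leq CNr^2.
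\end{align}

\emph{Step 3: three regions.} For $0<\delta<1<K$ split $\mathcal K$ into
\[
\mathcal K_0=\{\mathsf m(u^z)<\delta\},\qquad\mathcal K_1=\{\delta\leq\mathsf m(u^z)\leq K\},\qquad\mathcal K_2=\{\mathsf m(u^z)>K\}.
\]
By \eqref{eq:resc}, $|\mathcal K_1|\leq CNr^2/\delta\to0$ and $|\mathcal K_2|\leq CNr^2/K$. Lemma \ref{lem:cell}(a) yields
\[
\int_{\mathcal K_0}|\bar\omega_\eps|\dd z\leq C\delta^{\frac1{n-1}}+\frac{C\tilde\eps^\gamma}{Nr^2}=C\delta^{\frac1{n-1}}+o(1).
\]
By \eqref{eq:L2} and the Cauchy--Schwarz inequality,
\[
\int_{\mathcal K_2}|\bar\omega_\eps|\dd z\leq\frac C{\sqrt{\vartheta K}}+o(1).
\]
The distance to a convex cone is sublinear, so Lemma \ref{lem:cell}(b) gives
\[
\dist\Big(\int_{\mathcal K_1}\phi\,\big(\bar\omega_\eps,\bar M_\eps/b_\eps\big)\dd z,\ \CC\Big)\leq\frac{|\mathcal K_1|}{Nr^2}\,o(1)\to0.
\]

\emph{Step 4: conclusion.} By \eqref{eq:ap} and Jensen's inequality, $\bar M_\eps\geq\bar w_\eps\otimes\bar w_\eps$. Since $|\mathcal K_1|\to0$, we have $\mathbf 1_{\mathcal K\setminus\mathcal K_1}\bar w_\eps\rightharpoonup w$ in $L^2(\mathcal K)$. Hence every limit point of $\int_{\mathcal K\setminus\mathcal K_1}\phi\bar M_\eps\dd z$ dominates $\int\phi\,w\otimes w\dd z$. (Such a splitting of the energy is used in \cite{BJOS}.) Adding an element of $\{0\}\times\Sy_+$ does not increase the distance to $\CC$. Therefore
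\[
\dist\Big(\Big(\omega(\phi),\frac1b(M-w\otimes w)(\phi)\Big),\CC\Big)\leq C\delta^{\frac1{n-1}}+\frac C{\sqrt{\vartheta K}}.
\]
We let $\delta\to0$ and $K\to\infty$, and afterwards $\vartheta\to0$. This proves \eqref{eq:claim}. \qed

\subsection{Global existence}
\begin{proof}[Proof of Corollary \ref{cor:exist}]
We restart the flow whenever it has lost a fixed amount of volume. Restarting from the actual energy is a device from the theory of the compressible Euler system, cf. \cite{Fei}.

Choose $W$ affine for large $\rho$, and let $B=L\square$ contain the support of $\omega_0$. Solve the Neumann problem for \eqref{eq:GP} in $B$ with $N=1$ and the data from Theorem \ref{thm:abo}(b). Theorem \ref{thm:main} gives an integral dissipative solution in $B$ starting from $\omega_0$, with $E_0=|\omega_0|(B)$.

Let $t_1\in(0,\infty]$ be the first time at which $|\omega_t|(B)\leq E_0-1/L$. This is well defined by lower semicontinuity. By \eqref{eq:en}, $\tr R_t(B)\leq2/L$ for a.e. $t<t_1$. If $t_1<\infty$, repeat the construction from $\omega_{t_1}$ with initial energy $|\omega_{t_1}|(B)$. There are at most $LE_0$ restarts. We obtain a global integral solution $\omega^L$ in $B$ with $|\omega^L_t|(B)\leq E_0$ and $\tr R^L_t(B)\leq2/L$.

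Now let $L\to\infty$. By \eqref{eq:weak} a subsequence of $\omega^L_t$ converges for every $t$. The limits are integral cycles by the Federer--Fleming closure theorem \cite[4.2.16]{Fed}. The measures $|\omega^L_t|\dd t\otimes\delta_\tau$ on $Q\times\G$ converge along a subsequence to some $\lambda\otimes\nu$, and $R^L\to0$. Relations \eqref{eq:weak}--\eqref{eq:en} pass to the limit.
\end{proof}

\subsection{Concerning the limit energy}
\begin{proof}[Proof of Theorem \ref{thm:gamma}(a)]
Pass to a subsequence along which $E_\eps(u_\eps)/g$ converges to its lower limit, which we may assume finite, and $M_\eps\rightharpoonup^*M$. We run the argument of Section \ref{sec:many} without the time variable, with $\psi_1$ in place of $\psi$, and with the cone
\[
\CC_0=\{(A,S)\in\A\times\Sy:\ \|A\|_*\leq\tfrac12\tr S\}
\]
in place of $\CC$. The equation was used there only through Lemma \ref{lem:cell}. The static version of part (a) of that lemma is Lemma \ref{lem:iso}. The static version of part (b), for $\CC_0$, follows by contradiction from Theorem \ref{thm:abo}(a) and Lemma \ref{lem:aniso} with $A$ the identity. Steps 1--4 now give
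\[
\beta\|\omega(\phi)\|_*\leq\tfrac12\tr(M-w\otimes w)(\phi)\qquad\text{for }0\leq\phi\in C_c^\infty(\OO).
\]
Using fine partitions of unity we get $\beta\|\omega\|_*+\frac12|w|^2\dd x\leq\frac12\tr M$ as measures, and (a) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gamma}(b)]
By (a), \eqref{eq:jac} and a diagonal argument it suffices to prove the following. Given $\eta>0$ and finitely many test functions, for all small $\eps$ there is a map $u_\eps$ with $E_\eps(u_\eps)/g\leq\mathcal E(\omega,w)+C\eta$ such that the pairings of $(\omega_\eps-\omega,w_\eps-w)$ with the test functions are at most $C\eta$. Constants in front of $\eta$ will not depend on $\eta$.

\emph{Step 1: reductions.} Write $\omega=\curl v$ and $w=\sqrt\alpha\,v+w'$ with $\curl w'=0$. Here we take $w'=0$ if $\alpha>0$. Pull back the one-forms $v$ and $w'$ by diffeomorphisms which are $C^1$-close to the identity and map $\overline\OO$ into $\OO$. Then mollify them and cut off $v$. This increases $\mathcal E$ arbitrarily little. So we may assume that $v\in C_c^\infty(\R^n)$ and that $w'$ is smooth and curl-free near $\overline\OO$. Let $B$ be a ball containing $\overline\OO$ and the support of $v$.

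The measure $\omega$ is the Hodge dual of a normal current without boundary whose mass is $\|\omega\|_*(\R^n)$. By \cite[4.2.24]{Fed} this current is a flat limit of real polyhedral chains in a fixed ball whose masses converge to its mass and whose boundary masses tend to zero. Subtracting the cones over the boundaries, we get cycles. The coefficients of a polyhedral cycle solve a linear system with integer entries, so they can be approximated by rational solutions. Consequently we can choose a mollifier $\rho$ supported in $B_1(0)$, and then a polyhedral integral cycle $\Pi$ and an integer $q_0$, such that
\[
\sup_B\Big|\frac{\rho*\Pi}{q_0}-\omega\Big|\leq\eta,\qquad\frac1{q_0}\int_\OO\rho*|\Pi|\dd x\leq\|\omega\|_*(\OO)+\eta.
\]

Let $U=U_\eps$ be the maps which Theorem \ref{thm:abo}(b) provides for $\Pi$, on a large ball containing $\overline{B+B_1(0)}$ and the support of $\Pi$. We replace $U$ by $U/\max\{|U|,1-1/\ell\}$. This does not change the limits of the Jacobian and of the normalised energy, and it gives $|U|\leq1$ and $|\{|U|\neq1\}|\leq C\eps^2\ell^3$. By Theorem \ref{thm:abo}(a), $e_\eps(U)/(\pi\ell)\rightharpoonup^*|\Pi|$. Since $|\Pi|$ is supported in a compact null set, $\|jU\|_{L^1}=o(\sqrt\ell)$.

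\emph{Step 2: a random product.} Let $q=\lfloor N/q_0\rfloor$, and let $y_1,\dots,y_q$ be independent random points with density $\rho$. Put
\[
U_i=U(\cdot-y_i),\qquad\Upsilon=\prod_{i=1}^qU_i,\qquad h=q\,\rho*jU,\qquad p=\rho*|U|^2.
\]
Then $\curl h/(2\pi N)\to\rho*\Pi/q_0$ uniformly in $B$. By the Poincar\'e lemma there is, for small $\eps$, a smooth function $\varphi$ with $|h+\nabla\varphi-2\pi Nv|\leq CN\eta$ in $B$. The integer classes form a lattice in the first cohomology of a smooth neighbourhood of $\overline\OO$. So there is a smooth map $s$ with $|s|=1$ and $js=\nabla\varphi+\sqrt g\,w'+O(1)$ in $\OO$. Since $2\pi N/\sqrt g=\sqrt{\alpha_\eps}$, for small $\eps$ we have
\[
\big|(h+js)/\sqrt g-w\big|\leq C\eta,\qquad|h|+|js|\leq C\ell^2\qquad\text{in }\OO.
\]
We set $u_\eps=s\Upsilon$. By independence, $\E|\Upsilon|^2=p^q$, $\E\,j\Upsilon=p^{q-1}h$ and
\begin{align*}
\E|\nabla\Upsilon|^2&=qp^{q-1}\rho*|\nabla U|^2+q(q-1)p^{q-2}\big(|\rho*jU|^2+\tfrac14|\nabla p|^2\big),\\
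\E(1-|\Upsilon|^2)^2&\leq q\,\rho*(1-|U|^2)^2+q^2(1-p)^2.
\end{align*}
Moreover, $|1-p|+|\nabla p|\leq C\eps^2\ell^3$ and $|\nabla u_\eps|^2=|\nabla\Upsilon|^2+2js\cdot j\Upsilon+|js|^2|\Upsilon|^2$. Hence
\[
\E\,e_\eps(u_\eps)\leq q\,\rho*e_\eps(U)+\tfrac12|h+js|^2+o(1)\qquad\text{uniformly in }\OO.
\]
As $q\pi\ell/g\to\beta/q_0$, this gives $\limsup\E\,E_\eps(u_\eps)/g\leq\mathcal E(\omega,w)+C\eta$.

\emph{Step 3: choice of a realisation.} The bound on $1-p$ also shows that $ju_\eps-js-\sum_ijU_i\to0$ in $L^1(\OO)$ in expectation. Tested against a fixed function, $\sum_ijU_i$ has mean given by $h$ and variance at most $Cq\|jU\|_{L^1}^2=o(g)$. By \eqref{eq:jac}, the tested sum $\sum_iJU_i$ has variance at most $Cq=o(N^2)$. So the required bounds on the pairings hold with probability tending to one. By Markov's inequality, the energy is at most $1+\eta$ times its expectation with probability at least $\eta/(1+\eta)$. For small $\eps$ some realisation has both properties.
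\end{proof}

\section{Weak-strong uniqueness}\label{sec:ws}
We now compare a dissipative solution with a smooth one. The argument combines the relative energy of \cite{BDS,BM} with the calibrating field of \cite{JSm1}. For a divergence-free vector field $U$ we write $D_t=\partial_t+U\cdot\nabla$, and for $A\in\A$ we put
\[
\Lambda_UA=(\nabla U)A+A(\nabla U)^T,\qquad\Lambda_U^*A=(\nabla U)^TA+A\nabla U.
\]
These two maps are adjoint to each other, and $\Lambda_U\tau\cdot\tau=\nabla U:P_\tau$ for $\tau\in\G$.

\begin{definition}[Strong solution]\label{def:strong}
Let $\xi,\Psi\in C_c^\infty([0,T]\times\OO;\A)$ with $|\xi|\leq1$, and with $\Psi=0$ if $\alpha=0$. Put $V=\Div\Psi$ and $U=\alpha V+\beta\Div\xi$. A family $(\Omega_t)_{t\in[0,T]}$ of closed finite measures is a \emph{strong solution} if
\begin{enumerate}[(a)]
\item $\Omega_t=\xi|\Omega_t|$, and $\xi\in\G$ holds $|\Omega_t|$-a.e.;
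\item $\Omega$ is transported by $U$, that is, $\int X_t\cdot\dd\Omega_t$ is constant for every solution $X\in C_c^\infty([0,T]\times\OO;\A)$ to $D_tX=\Lambda_UX$;
\item for $\alpha>0$ we have $\Omega=\curl V$ and $\partial_tV=\Omega U-\nabla p$ with $p\in C_c^\infty([0,T]\times\OO)$;
\item there are a constant $C$ and a bounded function $h$ with
\[
\big|D_t|\xi|^2\big|\leq C(1-|\xi|^2),\qquad|D_t\xi+\Lambda_U^*\xi-h\xi|\leq C\sqrt{1-|\xi|^2}.
\]
\end{enumerate}
\end{definition}

For $\alpha>0$ this includes every smooth solution to \eqref{eq:HVBK} on the three-dimensional torus with zero mean and nowhere vanishing vorticity. One takes $\xi=\Omega/|\Omega|$, and (d) follows from $D_t\Omega+\Lambda_U^*\Omega=0$. For $\alpha=0$ it includes the classical flows, as we check next. Note that $-\tau$ is the rotation by a right angle in the normal plane.

\begin{lemma}
Let $(\Gamma_t)_{t\in[0,T]}$ be a smooth family of closed, embedded, oriented submanifolds of codimension two in $\OO$. Assume that its normal velocity is $-\tau H$, where $H$ is the mean curvature vector. Then $\Omega_t=\tau\,\mathcal H^{n-2}|_{\Gamma_t}$ is a strong solution with $\alpha=0$.
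\end{lemma}
\begin{proof}
Let $d$ be the distance to $\Gamma_t$ and $x_*$ the nearest point to $x$. Put $\xi=\chi(d^2)\tau(x_*)$. Here $\chi$ is smooth, $\chi(s)=1-s$ near zero, $0\leq\chi(s)<1$ for $s>0$, and the support of $\chi$ is so small that $\xi$ is smooth. Then $1-|\xi|^2$ is comparable to $\min\{d^2,1\}$.

On $\Gamma_t$ the normal derivatives of $\xi$ vanish. With a tangent orthonormal frame $(e_i)$ and $\tau e_i=0$ we find there
\[
U=\Div\xi=\sum_i(\partial_{e_i}\tau)e_i=-\tau\sum_i\partial_{e_i}e_i=-\tau H.
\]
So the volume-preserving flow of $U$ carries $\Gamma_0$ to $\Gamma_t$. It also transports the $(n-2)$-form dual to $X$, which gives (b).

Near $\Gamma_t$ we have $D_td^2=2(x-x_*)\cdot(U(x)-U(x_*))=O(d^2)$. This is the first bound in (d). For the second, let $e$ be a tangent vector carried by the flow, so that $D_te=(\nabla U)e$. Differentiating $\xi e=0$ gives $(D_t\xi+\Lambda_U^*\xi)e=0$. An antisymmetric matrix which annihilates the tangent space is a multiple of $\tau$. Hence, with $h=(D_t\xi+\Lambda_U^*\xi)\cdot\xi$, the smooth field $D_t\xi+\Lambda_U^*\xi-h\xi$ vanishes on $\Gamma_t$. It is therefore $O(\min\{d,1\})$.
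\end{proof}

\begin{theorem}\label{thm:ws}
Let $(\omega,v,\V)$ be a dissipative solution with initial energy $E_0$, and let $\Omega$ be a strong solution on $[0,T]$. Put
\[
F(t)=E_0-\int(\alpha\Psi+\beta\xi)\cdot\dd\omega_t+\frac\alpha2\int|V|^2\dd x.
\]
Then, for a.e. $t\in(0,T)$,
\begin{align}\label{eq:rel}
\frac\alpha2\int|v-V|^2\dd x+\beta\int\langle\nu_{t,x},1-\xi\cdot\tau\rangle\dd\lambda_t+\frac12\tr R_t(\OO)\leq F(t)\leq e^{Ct}F(0),
\end{align}
where $C$ depends only on the strong solution. If $\omega_0=\Omega_0$ and $E_0=\frac\alpha2\|V(0)\|_{L^2}^2+\beta|\Omega_0|(\OO)$, then on $[0,T]$ we have $\omega=\Omega$, $v=V$ and $\V=(|\Omega|,\delta_\xi,0)$.
\end{theorem}
\begin{proof}
The first inequality in \eqref{eq:rel} follows from \eqref{eq:en}. For the second we need the following identity. If $Y$ is smooth and divergence-free, $X\in C_c^\infty(\OO;\A)$ and $\omega$ is closed, then
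\begin{align}\label{eq:id}
\int\big(Y\cdot\nabla X-\Lambda_YX+Y\wedge\Div X\big)\cdot\dd\omega=0.
\end{align}
Indeed, the $(a,b)$ entry of the bracket is $\sum_c\partial_c\Theta_{abc}$, where $\Theta_{abc}=Y_aX_{bc}+Y_bX_{ca}+Y_cX_{ab}$ is totally antisymmetric.

By \eqref{eq:weak}, $F$ is Lipschitz, and by Definition \ref{def:strong}(c)
\[
F'=-\alpha\int(v-V)\cdot\Omega U\dd x-\beta\int\partial_t\xi\cdot\dd\omega_t-\int\nabla U:\dd M_t.
\]
For divergence-free fields $v$ and $V$ we have
\[
\Div(v\otimes V+V\otimes v)=-(\curl V)v-(\curl v)V+\nabla(v\cdot V).
\]
So for $\alpha>0$
\[
\int\nabla U:v\otimes v\dd x=\int\nabla U:(v-V)\otimes(v-V)\dd x-\int(v-V)\cdot\Omega U\dd x-\int(V\wedge U)\cdot\dd\omega_t.
\]
For every $\alpha$ we have $\alpha V\wedge U=\beta\,U\wedge\Div\xi$. We insert \eqref{eq:M} and use \eqref{eq:id} with $(Y,X)=(U,\xi)$. This gives
\[
F'=-\alpha\int\nabla U:(v-V)\otimes(v-V)\dd x-\int\nabla U:\dd R_t-\beta\int\langle\nu_{t,x},\mathcal R\rangle\dd\lambda_t,
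\]
where
\begin{align*}
\mathcal R(\tau)&=(D_t\xi-\Lambda_U\xi)\cdot\tau+\Lambda_U\tau\cdot\tau\\
&=D_t\xi\cdot\xi+(D_t\xi+\Lambda_U^*\xi)\cdot(\tau-\xi)+\Lambda_U(\tau-\xi)\cdot(\tau-\xi).
\end{align*}
Now
\[
1-\xi\cdot\tau=\tfrac12|\tau-\xi|^2+\tfrac12(1-|\xi|^2),\qquad|\xi\cdot(\tau-\xi)|\leq3(1-\xi\cdot\tau).
\]
So Definition \ref{def:strong}(d) yields $|\mathcal R(\tau)|\leq C(1-\xi\cdot\tau)$. Since $R_t\geq0$, the term containing $R_t$ is at most $C\tr R_t(\OO)$. Thus $F'\leq CF$, and Gronwall's lemma proves \eqref{eq:rel}.

Under the additional assumptions $F(0)=0$. Hence $v=V$, $R=0$, $\nu_{t,x}=\delta_{\xi(t,x)}$ and $\omega_t=\xi\lambda_t$, with $|\xi|=1$ holding $\lambda$-a.e. For $\alpha>0$ this finishes the proof.

Let $\alpha=0$, so that $U=\Div\xi$. Take $X\in C_c^\infty(\OO;\A)$ and $Y=\Div X$. Where $|\xi|=1$ the function $|\xi|^2$ is maximal, so $(Y\cdot\nabla\xi)\cdot\xi=0$ there. We use \eqref{eq:weak}, and then \eqref{eq:id} for the pairs $(Y,\xi)$ and $(U,X)$:
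\[
\frac{\mathrm d}{\mathrm dt}\int X\cdot\dd\omega_t=\int\Lambda_Y\xi\cdot\dd\omega_t=\int(Y\wedge U)\cdot\dd\omega_t=\int(U\cdot\nabla X-\Lambda_UX)\cdot\dd\omega_t.
\]
So $\omega$ is transported by $U$, as is $\Omega$. The equation $D_tX=\Lambda_UX$ can be solved backwards from any smooth compactly supported datum. Therefore $\omega_0=\Omega_0$ implies $\omega_t=\Omega_t$ for all $t\in[0,T]$.
\end{proof}

\begin{remark}
For well-prepared data, Theorems \ref{thm:main} and \ref{thm:ws} show that the whole family $\omega_\eps$ converges to the strong solution while that solution exists. Theorem \ref{thm:main} continues to describe every limit afterwards, and it also applies to data for which there is no strong solution at all.
\end{remark}

\end{document}
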